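\documentclass[10pt,a4paper]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools,stmaryrd,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Bb}{\mathbf{B}}
\newcommand{\Db}{\mathbf{D}}
\newcommand{\Eb}{\mathbf{E}}
\newcommand{\Gb}{\mathbf{G}}
\newcommand{\Hb}{\mathbf{H}}
\newcommand{\Ib}{\mathbf{I}}
\newcommand{\Vb}{\mathbf{V}}
\newcommand{\Sb}{\mathbf{S}}
\newcommand{\Ff}{\mathfrak{F}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Ic}{\mathcal{I}}
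\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\title[Minkowski bounds for flat singularities]{Minkowski bounds for flat singular points of area-minimizing mod$(2Q)$ hypercurrents and stable minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $T$ be an $m$-dimensional area-minimizing hypercurrent mod$(2Q)$ in a Riemannian manifold. We prove that its flat singular points, together with all its other non-classical singular points, have locally finite $(m-2)$-dimensional Minkowski content when $m\le 6$. For $m\ge7$ we prove this on an explicit open set containing every flat singular point. We also remove the minimizing hypothesis from the known rectifiability theorem. For every $Q$, the density $Q$ flat singular set of a stable codimension one varifold with no classical singularities of lower density is $(m-2)$-rectifiable, and has finite Minkowski content near each of its points. The same holds in any codimension for $C^{1,\alpha}$ stationary multigraphs and for classes of stationary varifolds with an $\eps$-regularity theorem.
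\end{abstract}

\maketitle

{\footnotesize\textbf{\textit{Key words---}} minimal surfaces, currents mod $p$, stable varifolds, branch points, rectifiability, Minkowski content, frequency function}

\section{Introduction and main results}

Fix integers $m,Q\ge2$. We follow \cite{Fed,DHMS} for the theory of currents mod$(p)$, and consider the following setting.

\begin{assumption}\label{a:T}
$\Sigma\subset\R^{m+n}$ is a complete $(m+1)$-dimensional submanifold of class $C^{3,\alpha_0}$ without boundary, and $\Omega\subset\R^{m+n}$ is open. $T$ is an $m$-dimensional representative mod$(2Q)$ which is area-minimizing mod$(2Q)$ in $\Sigma\cap\Omega$ and has no boundary mod$(2Q)$ in $\Omega$. Our statements are local, so we take the $C^{3,\alpha_0}$ bounds on $\Sigma$ to be uniform.
\end{assumption}

Interior singular points of $T$ are of three kinds. At a \emph{classical} point, some tangent cone is an open book, that is, a non-flat cone with an $(m-1)$-dimensional spine. At a \emph{flat} singular point, some tangent cone is supported in a plane. By White's theorem \cite{W86} such a point has density $Q$, and we write $\Ff_Q(T)$ for the set of these points. The remaining singular points form the stratum $\mathcal S^{m-2}(T)$. The non-classical singular set
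\[
\Nc(T)\coloneqq\Ff_Q(T)\cup\mathcal S^{m-2}(T)
\]
is relatively closed, and outside it the singular set is a $C^{1,\alpha}$ submanifold of dimension $m-1$ \cite{DHMSS1}.

For odd moduli there are no flat singular points, and De Lellis, Hirsch, Marchese, Spolaor and Stuvard \cite{DHMSS1} proved that the non-classical singular set is $(m-2)$-rectifiable with locally finite $\Hc^{m-2}$ measure. For even moduli, starting from the decay to flat tangent cones \cite{MW,DHMSS3}, they proved that $\Ff_Q(T)$ has dimension at most $m-2$ \cite{DHMSS2}. Skorobogatova \cite{Sk} then showed that $\Ff_Q(T)$ is $(m-2)$-rectifiable. This was extended to higher codimension in \cite{DMS}, and the local structure for $m=2$ was found in \cite{SSS}.

The proof in \cite{Sk} splits $\Ff_Q(T)$ into countably many pieces and bounds the Minkowski content of each; see \cite{CS} for measure bounds at points of locally highest density of integral currents. It gives no control on the sum over the pieces, which may accumulate at $\mathcal S^{m-2}(T)$. Our first result gives such control.

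Let $\theta_m$ be the infimum of the vertex densities of non-flat cones which are area-minimizing boundaries in $\R^{m+1}$. Then $\theta_m>1$ by Allard's theorem, and $\theta_m=+\infty$ for $m\le6$ by Simons' theorem. We say that a set has \emph{finite $(m-2)$-content} if there is $C$ such that, for each $s\in(0,1]$, it can be covered by $Cs^{2-m}$ balls of radius $s$. For bounded sets this is finiteness of the upper Minkowski content, and it implies finiteness of $\Hc^{m-2}$.

\begin{theorem}\label{t:modp}
Let $T$ satisfy Assumption \ref{a:T}. Then $\Nc(T)$ is $(m-2)$-rectifiable, and every compact subset of $\Nc(T)\cap\{\Theta(T,\cdot)<Q\theta_m\}$ has finite $(m-2)$-content. In particular, if $m\le6$, then $\Ff_Q(T)$ and $\Nc(T)$ have locally finite $\Hc^{m-2}$ measure in $\Omega$.
\end{theorem}

So for $m\le6$ the structure theorem for odd moduli holds for all moduli. For $m\ge7$, the open set $\{\Theta<Q\theta_m\}$ contains all flat and all classical points. We do not know whether finiteness persists near the remaining closed subset of $\mathcal S^{m-2}(T)$. There $T$ may collapse, at small scales, onto $Q$ copies of a non-flat minimizing boundary, and we lose our bound on the frequency.

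\subsection{Stable minimal hypersurfaces and stationary multigraphs}
For a stationary integral varifold $V$, let $\Ff_Q(V)$ be the set of singular points at which some tangent cone is a plane of multiplicity $Q$. For stable hypersurfaces, Krummel and Wickramasekera \cite{KW} proved rectifiability when $Q=2$, and \cite[Section 1.1]{Sk} records the case of higher multiplicity as open. We settle it for the class of stable varifolds studied by Minter and Wickramasekera \cite{MW}, which contains the Euclidean minimizers mod$(2Q)$.

\begin{theorem}\label{t:stable}
Let $V$ be a stationary integral $m$-varifold in an open subset of a Euclidean space. Assume one of the following:
\begin{enumerate}[\rm(a)]
\item $V$ has codimension one, stable regular part, and no classical singularities of density less than $Q$; that is, $V$ locally belongs to the class $\mathcal S_Q$ of \cite{MW};
\item $V$ belongs to a class with the $\eps$-regularity property up to multiplicity $Q$, in the sense of \cite[Section 1.1]{KMW};
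\item $V$ is the graph of a multi-valued $C^{1,\alpha}$ map, in any codimension.
\end{enumerate}
Then $\Ff_Q(V)$ is $(m-2)$-rectifiable, and each of its points has a neighbourhood in which it has finite $(m-2)$-content. In particular, $\Ff_Q(V)$ is discrete when $m=2$.
\end{theorem}

By \cite{BKMW}, case (b) includes all stationary two-valued Lipschitz graphs. For general $Q$, the best earlier result known to us is the bound $\dim_\Hc\Ff_Q(V)\le m-2$. It is due to Krummel, Minter and Wickramasekera \cite{KMW} in cases (a) and (b), and to Luchese \cite{Luc} in case (c). Discreteness for $m=2$ is conjectured in \cite[Section 1.1]{KMW}. Stanbury \cite{Sta} has proved rectifiability for the linear analogue of (c). For arbitrary stationary integral varifolds, the bound $m-1$ for the dimension of the singular set is announced in \cite{OAI}; we do not use it.

\subsection{Method of proof}
Both theorems rest on an estimate for stationary Lipschitz multigraphs, Theorem \ref{t:graph}. We study Almgren's frequency of the average-free part of the multigraph. To control its first variations in a ball, we compare the multigraph with one smooth minimal graph chosen for that ball. Frequency relative to a smooth minimal surface is also used in \cite{BD}. To exclude vanishing to infinite order, we glue the coefficients of the comparison graphs and follow Garofalo and Lin \cite{GL}. The gluing is an elementary version of the center manifold and of its ``splitting before tilting'' estimate \cite{Alm,DS2}. As in \cite{HS,KMW}, we allow energy to be lost in blow-up limits.

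We conclude with a version of the covering argument of Naber and Valtorta \cite{NV1} (cf.\ \cite{DMSV,Sk}). For Theorem \ref{t:modp} it is applied twice: to the frequency at scales where $T$ is flat, and to the mass ratio at larger scales. A Liouville theorem links the two regimes.

\section{Notation and preliminaries}\label{s:prelim}

We use the following notation; see \cite{DS1} for multi-valued maps and their graphs.
\begin{align*}
&B_r(x),\ \Bb_r(q)&&\text{open balls in $\R^m$ and in the ambient Euclidean space;}\\
&T_{q,r}&&\text{the push-forward of $T$ under $\xi\mapsto(\xi-q)/r$;}\\
&\mathcal A_Q(\R^{\bar n})&&\text{the space of unordered $Q$-tuples $\textstyle\sum_i\llbracket y_i\rrbracket$ of points of $\R^{\bar n}$;}\\
&u\ominus\varphi,\ |u|^2,\ |Du|^2&&\textstyle\sum_i\llbracket u_i-\varphi\rrbracket,\quad\sum_i|u_i|^2,\quad\sum_i|Du_i|^2;\\
&\bar u,\ v&&\text{the average $\textstyle\frac1Q\sum_iu_i$ and the average-free part $u\ominus\bar u$.}
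\end{align*}
Every quadratic expression in a multi-valued map and its derivatives is summed over the sheets. ``Rectifiable'' means countably rectifiable. On balls of radius comparable to $1$ we use the interpolation inequalities
\begin{equation}\label{e:interp}
\begin{aligned}
\sup|w|&\le C\|w\|_{L^2}^{2/(m+2)}&&\text{if }\Lip(w)+\|w\|_{L^2}\le C,\\
\sup|Dw|&\le C\sup|w|^{1/3}&&\text{if }\|w\|_{C^{1,1/2}}\le C.
\end{aligned}
\end{equation}

\subsection{Reduction to a single multigraph}

\begin{assumption}\label{a:u}
Let $M\ge1$, $\alpha\in(0,1)$ and $\eps>0$. The metric $g$ on $B_{10}\times\R^{\bar n}$ is $\eps$-close in $C^{2,\alpha}$ to the Euclidean one. The map $u:B_{10}\to\mathcal A_Q(\R^{\bar n})$ satisfies $\sup|u|+\Lip(u)\le\eps$, and:
\begin{enumerate}[(i)]
\item the varifold induced by its graph is stationary for $g$;
\item if $B_{2r}(x)\subset B_{10}$, $\tau\le1$, and $\lambda$ is affine with $|u\ominus\lambda|\le\tau r$ on $B_{2r}(x)$, then $|Du\ominus D\lambda|\le M(\tau+r)^\alpha$ a.e.\ on $B_r(x)$.
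\end{enumerate}
We let $\Sb$ be the compact set of $x\in\overline B_1$ for which there is an affine map $\lambda_x$ with
\[
|u(y)\ominus\lambda_x(y)|\le M|y-x|^{1+\alpha}\qquad\text{for all }y\in B_{10}.
\]
\end{assumption}

\begin{theorem}\label{t:graph}
There is $\eps=\eps(m,\bar n,Q,M,\alpha)>0$ with the following property. Let Assumption \ref{a:u} hold and let $\int_{B_1}|v|^2\ge\kappa>0$. Then $\Sb$ is $(m-2)$-rectifiable. Moreover, for all $x$ and $0<s\le r\le1$, the set $\Sb\cap B_r(x)$ can be covered by $C(r/s)^{m-2}$ balls of radius $s$, where $C=C(m,\bar n,Q,M,\alpha,\kappa)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:stable}, given Theorem \ref{t:graph}]
The classes in (a) and (b) are invariant under rotations and rescalings, and have the following property, by \cite[Theorem A]{MW} and by definition respectively. Suppose that a member is close enough to $Q|\R^m|$ in $\Bb_2$, and has $L^2$ height $\hat E$ over $B_1$. Then over $B_{1/2}$ it is the graph of a $Q$-valued map $u$ with $\sup|u|+\Lip(u)\le C\hat E$. At each density $Q$ singular point of this graph the tangent cone is unique, and the scale-invariant $L^2$ distance from it at scale $r<\frac14$ is at most $C\hat Er^{\alpha'}$, for a fixed $\alpha'>0$.

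Apply this at a small scale around a point of $\Ff_Q(V)$, and rescale. We get a map $u$ on $B_{10}$ with $\eps$ as small as we wish. Condition (ii) is trivial when $\tau$ is bounded below. For small $\tau$ it follows from the same property, applied at scale comparable to $r$ and relative to the graph of $\lambda$. By \eqref{e:interp}, the points of $\Ff_Q(V)$ over $\overline B_1$ project into $\Sb$. Here $M$ and $\alpha$ do not depend on $\eps$.

In case (c), split off the $Q$ sheets through the point, write them as a graph over the tangent plane (cf.\ \cite[Section 5]{DS1}) and rescale. Taylor's estimate gives $|Du\ominus D\lambda|\le C(\tau+r^\alpha)$ in (ii), and shows that the points of $\Ff_Q(V)$ over $\overline B_1$ project into $\Sb$.

In all cases $v\not\equiv0$ on $B_1$, since a single stationary graph of small slope is smooth. The points in question lie on the Lipschitz graph of $\bar u$, so Theorem \ref{t:graph} gives the result.
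\end{proof}

\subsection{Graphicality mod$(2Q)$}
We need four known facts about $T$ as in Assumption \ref{a:T}.
\begin{enumerate}[(M1)]
\item $T$ induces a varifold which is stationary in $\Sigma$. If $q_k\in\spt T$ stay in a compact subset of $\Omega$ and $r_k\to0$, then $T_{q_k,r_k}$ subconverges, mod$(2Q)$ and as varifolds, to a minimizer in a copy of $\R^{m+1}$ \cite{DHMS}.
\item In the open set $\{\Theta<Q\}$, $T$ is an area-minimizing integral current without boundary (\cite{W86}, \cite[Proposition 2.7]{DMS}). In small balls inside this set it is thus a sum of minimizing boundaries, and De Giorgi's regularity theorem applies to each.
\item Let $\mathbf C$ be a minimizing open book. If $r$ is small and $T_{q,r}$ is close enough to $\mathbf C$ in $\Bb_1$, then in $\Bb_{r/10}(q)$ all singular points are classical and all regular points have multiplicity less than $Q$ \cite[Section 1]{DHMSS1}.
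\item Put $\mathcal E(\pi,q,r)=r^{-m-2}\int_{\Bb_r(q)}\dist^2(\xi-q,\pi)\,d\|T\|(\xi)$ for an $m$-plane $\pi\subset T_q\Sigma$. Suppose that $\Theta(T,q)\ge Q$, that $\|T\|(\Bb_r(q))<(Q+\frac12)\omega_mr^m$, and that $E=\mathcal E(\pi,q,r)+r^2\|A_\Sigma\|_\infty^2$ is small enough. Then $\mathcal E(\pi,q,t)\le CE$ for all $t\le r$, and the tangent cones at $q$ are planes or open books. If one of them is $Q\llbracket\pi_q\rrbracket$, then $\mathcal E(\pi_q,q,t)\le C(t/r)^{\alpha_1}E$ for $t<r/2$, with a fixed $\alpha_1>0$.
\end{enumerate}
The last assertion of (M4) is \cite[Theorem 1.3]{DHMSS3}. The other two are established in its proof \cite[Section 3.1]{DHMSS3}, which uses only $\Theta(T,q)\ge Q$ until the limiting book is identified with $\pi_q$. That proof takes $\pi$ optimal, but any $\pi$ lies within $CE^{1/2}$ of an optimal plane.

We measure flatness by
\[
\mathsf f(q,r)\coloneqq\min_{\pi\subset T_q\Sigma}\sup\Big\{\int\zeta\,d\|T_{q,r}\|-Q\int_\pi\zeta\,d\Hc^m:\ \zeta\in C_c(\Bb_1),\ \Lip(\zeta)\le1\Big\}.
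\]

\begin{lemma}\label{l:graph}
Let $c_1=10^{-3}$. There are $M,\alpha$ such that, for each $\eps>0$, there are $\delta_1,r_1>0$ with the following property. Let $q\in\Nc(T)$, $r\le r_1$, $\Bb_r(q)\subset\Omega$ and $\mathsf f(q,r)\le\delta_1$. Use coordinates on $\Sigma$ given by projection to $T_q\Sigma$, centered at $q$ and dilated by $(c_1r)^{-1}$. Then the varifold of $T$ in $\Bb_{r/4}(q)$ is, over $B_{10}$, the graph of a map $u$ satisfying Assumption \ref{a:u} with $\bar n=1$. Every point of $\Bb_{c_1r}(q)$ which lies in $\Nc(T)$, or is regular of multiplicity $Q$, projects into $\Sb$.
\end{lemma}

\begin{proof}
Let $\mathcal Z=\{\Theta\ge Q\}$, a closed set. Consider $z\in\spt T$ and $t>0$ such that $\|T\|(\Bb_t(z))\le(Q+\frac14)\omega_mt^m$ and $\spt T\cap\Bb_t(z)$ lies within $\tau t$ of $z+\pi$, where $\pi\subset T_z\Sigma$ and $\tau+t$ is small. We claim that $z$ is regular unless $z\in\mathcal Z$, and that any tangent plane at $z$ is within $C(\tau+t)$ of $\pi$.

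If $z\in\mathcal Z$, then (M4) and Allard's height bound give
\begin{equation}\label{e:cone}
\dist(\xi-z,\pi)\le C(\tau+t)|\xi-z|\qquad\text{for }\xi\in\spt T\cap\Bb_{t/2}(z),
\end{equation}
which suffices. Otherwise let $t'=\min\{\dist(z,\mathcal Z),ct\}$, with $c$ a small constant. Then $\spt T\cap\Bb_{t'}(z)$ lies within $C(\tau+t)t'$ of $z+\pi$. This is clear if $t'=ct$, and otherwise follows from (M4) at a nearest point of $\mathcal Z$, with radius $(1-c)t$. Now (M2) and the gradient estimate for minimal graphs prove the claim.

The claim applies at every $z\in\spt T\cap\Bb_{r/4}(q)$ with $t=r/4$, and $\tau\to0$ as $\delta_1,r_1\to0$. In particular $q\in\mathcal Z$. By \eqref{e:cone}, a vertical line through a point of $\mathcal Z$ meets the support only there. Away from the projection of $\mathcal Z$, the current is locally a sum of smooth graphs of small slope. To count them over a point $x$, take $z\in\mathcal Z$ whose projection is nearest to $x$, at distance $t$. By \eqref{e:cone}, monotonicity, and the compactness and constancy theorems, $T_{z,4t}$ is close as a varifold to a plane of multiplicity $Q$. So there are $Q$ sheets over $B_t(x)$, counted with multiplicity.

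The ordered sheets define $u$, which has small Lipschitz constant by the claim and \eqref{e:cone}. The claim also gives (ii) for small $\tau$, and (ii) is trivial otherwise. The rescaled metric is close to Euclidean in $C^{2,\alpha_0}$ for small $r_1$; we cut it off far from the graph. Finally, by the claim and (M4), the points named in the statement have a plane of multiplicity $Q$ as tangent cone. The decay in (M4) and \eqref{e:interp} place their projections in $\Sb$.
\end{proof}

From now until the end of Section \ref{s:concl1} we work under Assumption \ref{a:u}. Constants depend only on $m,\bar n,Q,M,\alpha$ unless we say otherwise, and $\eps$ is small in terms of these.

\section{Comparison graphs and first variations}

Let $F(x,y,p)$ be the area integrand for graphs in the metric $g$. In the Euclidean case $F-1-\frac12|p|^2=O(|p|^4)$. Cut this difference off outside a small ball in $p$, and then take $\eps$ small. We obtain an integrand
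\[
\tilde F=1+\tfrac12|p|^2+P(x,y,p),\qquad\|P\|_{C^2}\le c_0,
\]
which equals $F$ for $|p|\le p_0$. Here $c_0$ is a small dimensional constant, $p_0>0$ is fixed, and $P$ and $P_p$ are bounded in $C^{2,\alpha}$. Write $F'=(\tilde F_y,\tilde F_p)$ and $jw=(w,Dw)$. Stationarity under vertical deformations gives
\begin{equation}\label{e:vertical}
\int\sum_iF'(x,ju_i)\cdot j(\eta u_i+\zeta)=0
\end{equation}
for compactly supported smooth $\eta(x)\in\R$ and $\zeta(x)\in\R^{\bar n}$. By approximation they may be Lipschitz. Test with $\eta^2v_i$. As $\sum_iv_i=0$, we may subtract $F'(x,j\bar u)$ from $F'(x,ju_i)$, and the difference is $(0,Dv_i)+O(c_0|jv_i|)$. This gives the Caccioppoli inequality
\begin{equation}\label{e:cacc}
\int_{B_r(x)}|Dv|^2\le\frac{C}{(R-r)^2}\int_{B_R(x)}|v|^2\qquad\text{for }r<R,\ B_R(x)\subset B_{10}.
\end{equation}

\begin{lemma}\label{l:comp}
Let $\beta=\alpha^2/(m+2)$. There is $\delta_0>0$ such that the following holds. Let $B_{4r}(x)\subset B_{10}$, $r\le1$, and suppose that
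\[
N\coloneqq r^{-2}\int_{B_{4r}(x)}|v|^2,\qquad\delta\coloneqq(r^{-m}N)^{1/2}\le\delta_0.
\]
Then there is $\varphi=\varphi_{x,r}:B_{2r}(x)\to\R^{\bar n}$ with minimal graph such that, on $B_{2r}(x)$,
\begin{gather}
r\|D^2\varphi\|_\infty+r^{3/2}[D^2\varphi]_{1/2}\le C,\label{e:c1}\\
r^{-1}|u\ominus\varphi|+|Du\ominus D\varphi|\le C\delta^\beta\quad\text{a.e.},\label{e:c2}\\
\int_{B_{2r}(x)}r^{-2}|\bar u-\varphi|^2+|D\bar u-D\varphi|^2\le C\delta^{2\beta}N.\label{e:c3}
\end{gather}
\end{lemma}

\begin{proof}
Translate and dilate so that $x=0$, $\bar u(0)=0$ and $r=1$. This preserves (i), (ii) and the bounds on $g$ and $\Lip(u)$. For $R\in\{3,\frac72\}$, let $\varphi_R$ minimize $\int\tilde F$ in $\bar u+W^{1,2}_0(B_R)$. It solves $\Delta\varphi=P_y-\dv P_p$, with $P_y$ and $P_p$ bounded, so it lies in $W^{1,2m}_{\rm loc}$. Its difference quotients solve linear systems whose leading coefficients are $c_0$-close to the identity. The Calder\'on--Zygmund estimate therefore gives interior $W^{2,2m}$ bounds, hence $C^{1,1/2}$ bounds. Schauder estimates then give $\|\varphi_R\|_{C^{2,1/2}(B_{R-1/4})}\le C$.

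Since $\sum_ijv_i=0$, Taylor's formula gives
\[
\frac1Q\sum_iF'(x,ju_i)=F'(x,j\bar u)+e,\qquad|e|\le C|jv|^{1+\alpha}.
\]
Test \eqref{e:vertical} and the equation of $\varphi_R$ with $\bar u-\varphi_R$, and subtract. By the Poincar\'e inequality, the smallness of $c_0$, and \eqref{e:cacc},
\begin{equation}\label{e:avg}
\|\bar u-\varphi_R\|_{W^{1,2}(B_R)}\le C\|e\|_{L^2(B_R)}\le C\delta\,\|jv\|_{L^\infty(B_R)}^\alpha\le C\delta.
\end{equation}
If $\delta=0$ we are done. Otherwise put $s=\delta^{1/(m+2)}$. By \eqref{e:interp}, $|u\ominus\varphi_R|\le Cs^2$ on $B_{R-1/4}$. For $y\in B_{R-1/2}$, apply (ii) on $B_{2s}(y)$, with $\lambda$ the first order Taylor polynomial of $\varphi_R$ at $y$. We find $|Du\ominus D\varphi_R|\le Cs^\alpha$ a.e.\ on $B_{R-1/2}$.

The case $R=\frac72$ shows that $|jv|\le Cs^\alpha$ on $B_3$. Inserting this in \eqref{e:avg} for $R=3$, we obtain all three estimates for $\varphi=\varphi_3$. Finally $|D\varphi|\le C(\eps+\delta_0^\beta)<p_0$ on $B_2$, so the graph is minimal there.
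\end{proof}

For small $p$, let $\gamma_{jk}$ be the metric induced by $g(x,y)$ on the graph of the linear map $p$, and let $\perp$ denote the $g$-normal projection. Define $A(x,y,p)=(a,h)$ by
\[
a^{jk}=\sqrt{\det\gamma}\,\gamma^{jk},\qquad h(y_1,y_2)=g\big((0,y_1)^\perp,(0,y_2)^\perp\big).
\]
This is a Lipschitz function of $(x,y,p)$. By taking $\eps$ and $\delta_0$ small, all pairs $(a,h)$ below are within $\frac1{100}$ of the identity matrices. Put $A_\varphi=A(\cdot,\varphi,D\varphi)$. For a field of pairs $A=(a,h)$, set $|Dv|_A^2=a^{jk}h(\partial_jv,\partial_kv)$ and
\begin{align*}
\Oc_A(\eta)&\coloneqq\int\eta|Dv|_A^2+a^{jk}h(v,\partial_kv)\,\partial_j\eta,\\
\Ic_A(X)&\coloneqq\int|Dv|_A^2\dv X-2a^{jk}h(\partial_lv,\partial_kv)\,\partial_jX^l.
\end{align*}

\begin{lemma}\label{l:var}
In the setting of Lemma \ref{l:comp}, let $L=1+\|D^2\varphi\|_\infty$. There is a function $f$ with $|f|\le CL|v||jv|$ such that, for Lipschitz $\eta$ and $X$ compactly supported in $B_{2r}(x)$,
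\begin{align*}
\Big|\Oc_{A_\varphi}(\eta)+\int\eta f\Big|&\le C\delta^\beta r\|D\eta\|_\infty N,\\
|\Ic_{A_\varphi}(X)|&\le CL\int|X||jv|^2+C\delta^\beta\|DX\|_\infty N.
\end{align*}
\end{lemma}

\begin{proof}
We may take $\eta$ and $X$ smooth. Let $\hat g$ be the pull-back of $g$ by $(x,y)\mapsto(x,y+\varphi(x))$. The graphs of $w=u\ominus\varphi$ and of $0$ are stationary for $\hat g$. Let $\xi(p)=\bigwedge_j(e_j,p_j)$, and define an $m$-form and a remainder by
\[
\omega\coloneqq\hat g(\,\cdot\,,\xi(0))/|\xi(0)|_{\hat g},\qquad R(x,y,p)\coloneqq|\xi(p)|_{\hat g}-\omega(\xi(p)).
\]
Both depend on $(x,y)$ through smooth functions of $g(x,y+\varphi(x))$ and $D\varphi(x)$. We have $R=|\xi'|^2/(|\xi|+\omega(\xi))$, where $\xi'$ is the part of $\xi(p)$ orthogonal to $\xi(0)$. So the Taylor series of $R$ in $p$ starts with $\frac12|p|^2_{A}$, where $A=A(x,y+\varphi,D\varphi)$. Moreover
\[
|R_x|\le CL|p|^2,\qquad|R_y|\le C|p|^2,\qquad|d\omega|+|D_yd\omega|\le CL.
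\]

The area of the graph of $w$ is $\int\sum_iR(x,jw_i)$ plus the integral of $\omega$ over the graph. As a current, this graph has no boundary over $B_{2r}(x)$ \cite[Theorem 2.1]{DS1}. Vary it along $(X(x),\eta(x)y)$ and use Cartan's formula for the second term. We obtain
\begin{multline*}
0=\int\sum_i\Big[R_p:D(\eta w_i)+\eta R_y\cdot w_i+R\dv X-R_p:(Dw_i\,DX)+R_x\cdot X\\
+d\omega\big((0,\eta w_i-Dw_iX)\wedge\xi(Dw_i)\big)\Big].
\end{multline*}
The same computation for vertical variations of the zero graph gives $d\omega_{(x,0)}((0,Y)\wedge\xi(0))=0$ for all $Y$. Hence
\[
\big|d\omega_{(x,w_i)}\big((0,Y)\wedge\xi(Dw_i)\big)\big|\le CL|Y||jw_i|.
\]
Now $|jw|\le C\delta^\beta$ by \eqref{e:c2}, and $\int_{B_{2r}(x)}r^{-2}|w|^2+|Dw|^2\le CN$ by \eqref{e:cacc} and \eqref{e:c3}. Taking $X=0$, and then $\eta=0$, we get the two estimates with $w$ in place of $v$, and with $f=\sum_id\omega((0,w_i)\wedge\xi(Dw_i))$.

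Finally $w_i=v_i+(\bar u-\varphi)$ and $Lr\le C$. By \eqref{e:c3}, replacing $w$ by $v$ produces errors of the allowed size. So does truncating $f$ at $\pm CL|v||jv|$.
\end{proof}

\begin{corollary}\label{c:frozen}
Suppose in addition that $|Du\ominus p|\le\tau\le1$ a.e.\ on $B_{2r}(x)$, where $|p|\le\eps$. Let $A$ be the constant pair $A(x,\bar u(x),p)$, and let $\sigma=(r+\tau+\delta^\beta)^{1/3}$. Then
\[
|\Oc_A(\eta)|\le C\sigma r\|D\eta\|_\infty N,\qquad|\Ic_A(X)|\le C\sigma\|DX\|_\infty N.
\]
\end{corollary}

\begin{proof}
By \eqref{e:c2}, $|D\varphi-p|+|A_\varphi-A|\le C\sigma^3$. By \eqref{e:c1} and \eqref{e:interp}, $Lr\le C\sigma$. Now use Lemma \ref{l:var} and \eqref{e:cacc}.
\end{proof}

\section{Frequency function and radial variations}

Fix a center $x$ and a field $A=(a,h)$ with Lipschitz constant $L$. As functions of $y$, put
\begin{gather*}
\nu=a(x)^{-1}(y-x),\qquad d^2=\nu\cdot(y-x),\qquad\mu=d^{-2}\,a\nu\cdot\nu,\qquad Z=\mu^{-1}a\nu,\\
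\psi_r=(1-d^2/r^2)_+^2,\qquad\chi_r=4(1-d^2/r^2)_+.
\end{gather*}
Then $0.9|y-x|\le d\le1.1|y-x|$. If $A$ is constant, then $\mu=1$ and $Z=y-x$. Define
\begin{align*}
\Hb(r)&=r^{-m}\int\chi_r\mu\,|v|_h^2,&\Db(r)&=r^{2-m}\int\psi_r|Dv|_A^2,\\
\Eb(r)&=r^{-m}\int\chi_r\mu\,h(v,\partial_Zv),&\Gb(r)&=r^{-m}\int\chi_r\mu\,|\partial_Zv|_h^2,
\end{align*}
and the frequency $\Ib=\Db/\Hb$. Note that $r^m\Hb(r)$ is nondecreasing and that
\begin{equation}\label{e:Hballs}
c\int_{B_{r/2}(x)}|v|^2\le r^m\Hb(r)\le C\int_{B_{2r}(x)}|v|^2.
\end{equation}
We have $\nabla\psi_r=-r^{-2}\chi_r\nu$, $\ r\partial_r\psi_r=r^{-2}d^2\chi_r$ and $r\partial_r\chi_r=-Z\cdot\nabla\chi_r$. Also $\mu-1$, $DZ-\mathrm{Id}$ and $\dv(a\nu)-m$ are $O(Ld)$. Direct computation, with one integration by parts for $\Hb'$, gives
\begin{align}
r\Hb'&=2\Eb+O(Lr)\Hb,\qquad\Db-\Eb=r^{2-m}\Oc_A(\psi_r),\label{e:H}\\
r\Db'&=(2-m)\Db+r^{-m}\int\chi_rd^2|Dv|_A^2=2\Gb-r^{2-m}\Ic_A(\psi_rZ)+O(Lr)\Db.\label{e:D}
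\end{align}

\subsection{Constant coefficients}
If $A$ is constant and $\Hb>0$, then
\begin{equation}\label{e:I}
r\Ib'=2\Vb+\frac{r\Db'-2\Gb}{\Hb}-2\Ib\,\frac{\Db-\Eb}{\Hb},\qquad\Vb\coloneqq\frac1{r^m\Hb}\int\chi_r|\partial_Zv-\Ib v|_h^2.
\end{equation}
Whenever Corollary \ref{c:frozen} applies, it yields
\begin{equation}\label{e:err}
|\Db-\Eb|+|r\Db'-2\Gb|\le\sigma(r)\Hb(10r),
\end{equation}
with $\sigma(r)=C(r+\tau+\delta^\beta)^{1/3}$. Such an estimate propagates doubling to smaller scales.

\begin{lemma}\label{l:prop}
For each $\Lambda\ge1$ there is $\eps_\Lambda>0$ with the following property. Let $A$ be constant, $B_{20r_0}(x)\subset B_{10}$, and
\begin{equation}\label{e:start}
0<\int_{B_{20r_0}(x)}|v|^2\le\Lambda\int_{B_{r_0/2}(x)}|v|^2.
\end{equation}
Suppose that \eqref{e:err} holds on $(r',r_0]$, where $r'\ge0$, with $\sup\sigma+\int_{r'}^{r_0}\sigma\frac{dr}r\le\eps_\Lambda$. Then $\Ib\le C(\Lambda)$ and $0<\Hb(10r)\le C(\Lambda)\Hb(r)$ on $(r',r_0]$.
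\end{lemma}

\begin{proof}
By \eqref{e:cacc} and \eqref{e:Hballs}, $\Db(r_0)+\Hb(10r_0)\le\Lambda_1\Hb(r_0)$ with $\Lambda_1=C\Lambda$. Put $\Gamma=\Lambda_110^{m+4\Lambda_1+3}$. Consider the maximal interval ending at $r_0$ on which $0<\Hb(10r)\le2\Gamma\Hb(r)$. There \eqref{e:I} gives $r(\log(1+\Ib))'\ge-4\Gamma\sigma$. For small $\eps_\Lambda$ it follows that $\Ib\le2\Lambda_1+1$, and then that $r\Hb'/\Hb\le4\Lambda_1+3$. So $\Hb$ does not reach zero at a positive radius.

Integrate the last bound from $r$ to $\min\{10r,r_0\}$. If $10r>r_0$, use also $\Hb(10r)\le10^m\Hb(10r_0)$. We get $\Hb(10r)\le\Gamma\Hb(r)$. By continuity the interval is all of $(r',r_0]$.
\end{proof}

\subsection{Unique continuation}
We now find a scale at which \eqref{e:start} holds. Set $K=1+6/\beta$. With $y$ ranging over $\overline B_9$, define
\begin{gather*}
\rho(y)\coloneqq\max\Big\{t\in[0,1]:\int_{B_t(y)}|v|^2\ge t^{m+2K}\Big\},\\
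\ell(x)\coloneqq\max_y\Big(\rho(y)-\frac{|x-y|}{100}\Big),\qquad r_x\coloneqq\max\{\rho(y):|x-y|\le200\rho(y)\}.
\end{gather*}
The function $\rho$ is upper semicontinuous, so the maxima exist. All three functions are at most $C\eps^{1/K}$, and $\ell\ge\rho$ is $\frac1{100}$-Lipschitz. If $y\in B_8$, $\rho=\rho(y)>0$, $|z-y|\le200\rho$ and $r_0=10^3\rho$, the definition of $\rho$ gives
\begin{equation}\label{e:stop}
\rho^{m+2K}\le\int_{B_{r_0/2}(z)}|v|^2\le\int_{B_{20r_0}(z)}|v|^2\le C\rho^{m+2K}.
\end{equation}

\begin{lemma}\label{l:lower}
For such $y$ and $z$ we have $\int_{B_\rho(z)}|v|^2\ge c\rho^{m+2K}$.
\end{lemma}

\begin{proof}
For $r\in(\rho/4,r_0]$, Corollary \ref{c:frozen} applies at $z$ with $p=0$, $\tau=C\eps$ and $\delta\le C\rho^{K-1}$. So \eqref{e:err} holds with $\sigma\to0$ as $\eps\to0$. By \eqref{e:stop} and Lemma \ref{l:prop}, $c\rho^{2K}\le\Hb(5r_0)\le C\Hb(\rho/2)$. Now use \eqref{e:Hballs}.
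\end{proof}

\begin{lemma}\label{l:glue}
On $B_7$ there are a field $A$ with $\Lip(A)\le C$ and a function $f$ with $|f|\le C|v||jv|$ such that, for every center $x\in\overline B_1$ and every $r\in(10r_x,4]$,
\[
\Big|\Oc_A(\psi_r)+\int\psi_rf\Big|\le C\int\chi_r|v|^2,\qquad|\Ic_A(\psi_rZ)|\le Cr\int\psi_r|Dv|^2+C\int\chi_r|v|^2.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: bounded curvature.} Let $z\in\overline B_7$ and $\ell(z)\le s\le\frac14$, with $s>0$. On $B_{4s}(z)$ we have $\delta\le C\min\{s^{K-1},\eps/s\}$. So $\delta\le\delta_0$ and $\delta^\beta\le Cs^6$. For $s\le\frac18$, \eqref{e:c2} gives $|D\varphi_{z,s}-D\varphi_{z,2s}|\le Cs^6$ on $B_{2s}(z)$. By \eqref{e:c1} and \eqref{e:interp}, $|D^2\varphi_{z,s}-D^2\varphi_{z,2s}|\le Cs$ there. Summing over the dyadic multiples of $s$, and using \eqref{e:c1} at the last one, we get $\|D^2\varphi_{z,s}\|_\infty\le C$.

\emph{Step 2: gluing.} For small $t>0$ let $\ell^t=\max\{\ell,t\}$. Choose a maximal set of points $z_j\in\overline B_7$ such that the balls $B_{\ell_j/4}(z_j)$ are disjoint, where $\ell_j=\ell^t(z_j)$. The balls $B_{3\ell_j/4}(z_j)$ cover $\overline B_7$. The balls $B_{10\ell_j}(z_j)$ have bounded overlap, and $\ell^t$ is comparable to $\ell_j$ on each. Take a partition of unity $\vartheta_j\in C_c^\infty(B_{\ell_j}(z_j))$ on $B_7$ with $|D\vartheta_j|\le C/\ell_j$.

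Let $A_j$ and $f_j$ be given by Lemma \ref{l:var} for $\varphi_{z_j,\ell_j}$. Put $A^t=\sum\vartheta_jA_j$ and $f^t=\sum\vartheta_jf_j$. By \eqref{e:c2}, $|A_j-A_k|\le C\ell_j^6$ on overlaps. With Step 1 this gives
\[
\Lip(A^t)\le C,\qquad|f^t|\le C|v||jv|,\qquad|A^t-A_j|\le C\ell_j^6\ \text{ on }B_7\cap\spt\vartheta_j.
\]
Along a sequence $t\to0$, $A^t$ converges uniformly to some $A$, and $f^t$ converges weakly-$*$ to some $f$.

Fix $x$ and $r$ as in the statement, define $\psi_r,\chi_r,Z$ from $A$, and let $\mathsf E=\{d<r\}\subset B_6$. For $\xi\in\mathsf E$ with $\ell(\xi)>0$, choose $y=y(\xi)\in B_8$ attaining the maximum in the definition of $\ell(\xi)$. Then
\begin{equation}\label{e:y}
|\xi-y|\le100\rho(y),\qquad\ell(\xi)\le\rho(y)\le r/10.
\end{equation}
For the last inequality, either $|x-y|\le200\rho(y)$ and so $\rho(y)\le r_x$, or $100\rho(y)\le|x-\xi|\le2r$.

Let $t<r/10$, and apply Lemma \ref{l:var} to $\vartheta_j\psi_r$ and $\vartheta_j\psi_rZ$, for the balls $B_{\ell_j}(z_j)$ which meet $\mathsf E$. By \eqref{e:y} these have $\ell_j\le r$. So both test functions have gradient at most $C/\ell_j$, and $|B_{10\ell_j}(z_j)\cap\mathsf E|\ge c\ell_j^m$. Also $N\le C\ell_j^{m+2K-2}$. Replace $A_j$ by $A^t$, sum over $j$, and let $t\to0$. We obtain
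\[
\Big|\Oc_A(\psi_r)+\int\psi_rf\Big|\le C\int_{\mathsf E}\ell^{2K+1},\qquad|\Ic_A(\psi_rZ)|\le Cr\int\psi_r|jv|^2+C\int_{\mathsf E}\ell^{2K+1}.
\]

\emph{Step 3: the error term.} Let $y=y(\xi)$ and $\rho=\rho(y)$. By \eqref{e:y}, moving from $\xi$ towards $x$ we find $z$ with $|z-\xi|\le4\rho$ and $B_\rho(z)\subset\{d<r-\rho\}$. On this ball $\chi_r\ge4\rho/r\ge\rho$. Lemma \ref{l:lower} gives
\[
\rho^{m+2K+1}\le C\int_{B_{110\rho}(y)}\chi_r|v|^2.
\]
By Vitali's lemma we can select disjoint balls $B_{110\rho_k}(y_k)$ of this kind so that each such $\xi$ lies in some $B_{550\rho_k}(y_k)$ with $\ell(\xi)\le2\rho_k$. Thus $\int_{\mathsf E}\ell^{2K+1}\le C\sum_k\rho_k^{m+2K+1}\le C\int\chi_r|v|^2$. Since $\psi_r\le\chi_r$, the proof is complete.
\end{proof}

\begin{proposition}\label{p:ucp}
Let $\int_{B_1}|v|^2\ge\kappa>0$. Then \eqref{e:start} holds with $\Lambda=\Lambda(\kappa)$ for all $x\in\overline B_1$ and $r_0\in(40r_x,\frac1{10}]$.
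\end{proposition}

\begin{proof}
Use $A$ and $f$ from Lemma \ref{l:glue}, and put $\tilde\Db=\Db+r^{2-m}\int\psi_rf$. On $(10r_x,4]$, that lemma and \eqref{e:H}, \eqref{e:D} give
\[
|\tilde\Db-\Db|\le Cr\sqrt{\Db\Hb}+Cr^2\Hb,\qquad|\tilde\Db-\Eb|\le Cr^2\Hb,\qquad|r\Db'-2\Gb|\le Cr(\Db+\Hb).
\]
In particular $\Db\le2\tilde\Db+C\Hb$, and $r^{-m}\int\chi_rd^2|Dv|^2\le C(\Gb+\Db+\Hb)$ by \eqref{e:D}. Since
\[
r(\tilde\Db-\Db)'=(2-m)(\tilde\Db-\Db)+r^{-m}\int\chi_rd^2f,
\]
the Cauchy--Schwarz inequality yields $|r\tilde\Db'-2\Gb|\le Cr(\Db+\Hb+\sqrt{\Gb\Hb})$.

Where $\Hb>0$, put $\tilde\Ib=\tilde\Db/\Hb$, $e=\Eb/\Hb$ and $\tilde\Vb=\Gb/\Hb-e^2\ge0$. Then $|\tilde\Ib-e|\le Cr^2$ and
\[
r\tilde\Ib'\ge2\tilde\Vb+2e(e-\tilde\Ib)-Cr\big(1+|\tilde\Ib|+\tilde\Vb^{1/2}\big)\ge-Cr(1+|\tilde\Ib|).
\]
We have $\Hb(4)\ge c\kappa$ and $|\tilde\Db(4)|\le C$. Integrating downwards from $r=4$ gives $\tilde\Ib\le C(\kappa)$, and so $r\Hb'\le C(\kappa)\Hb$, as long as $\Hb>0$. Hence $\Hb>0$ on all of $(10r_x,4]$, and $\Hb(40r_0)\le C(\kappa)\Hb(r_0/4)$. We conclude by \eqref{e:Hballs}.
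\end{proof}

\subsection{Almost-monotonicity on $\Sb$}
For $x\in\Sb$, let $\Hb(x,r)$, $\Ib(x,r)$ and so on be computed with the constant pair $A(x,\bar u(x),D\lambda_x)$. Put $\gamma_0=\alpha\beta/3$.

\begin{proposition}\label{p:mono}
Let $\int_{B_1}|v|^2\ge\kappa>0$. There are $r_*,C,C_1>0$, depending also on $\kappa$, such that $J(x,r)\coloneqq\Ib(x,r)+C_1r^{\gamma_0}$ satisfies, for $x\in\Sb$, $r\le r_*$ and $\theta\in(0,1]$,
\begin{gather}
0\le J\le C,\qquad r\partial_rJ\ge2\Vb+r^{\gamma_0},\qquad|J-\Eb/\Hb|\le Cr^{\gamma_0},\label{e:mono}\\
0<\int_{B_{2r}(x)}|v|^2+r^2|Dv|^2\le C\int_{B_r(x)}|v|^2,\label{e:doub}\\
\int_{B_{\theta r}(x)}|v|^2\le C\theta^{m+2+\alpha}\int_{B_r(x)}|v|^2.\label{e:decay}
\end{gather}
\end{proposition}

\begin{proof}
By the definition of $\Sb$ and (ii), Corollary \ref{c:frozen} applies for small $r$ with $p=D\lambda_x$, $\delta\le Cr^\alpha$ and $\tau\le Cr^{\alpha^2}$. So \eqref{e:err} holds with $\sigma(r)=Cr^{\gamma_0}$, where neither $C$ nor the range of $r$ depends on $\kappa$.

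Choose $r_*$ so small that this $\sigma$ meets the requirement of Lemma \ref{l:prop} on $(0,r_*]$ for $\Lambda=\Lambda(\kappa)$. If $40r_x<r_*$, we apply that lemma with $r_0=r_*$, by Proposition \ref{p:ucp}. Otherwise we apply it with $r_0=10^3r_x\ge r_*$. This is allowed because \eqref{e:stop} gives \eqref{e:start} with $\Lambda$ independent of $\kappa$, while $r_0\le C\eps^{1/K}$. In both cases $\Ib\le C$ and $0<\Hb(10r)\le C\Hb(r)$ on $(0,r_*]$.

Now \eqref{e:mono} follows from \eqref{e:I} and \eqref{e:err}. After decreasing $r_*$, \eqref{e:doub} follows from \eqref{e:Hballs} and \eqref{e:cacc}. Next, $r\Hb'/\Hb=2J+O(r^{\gamma_0})$ and $\Hb\le Cr^{2+2\alpha}$, so $J(x,0^+)\ge1+\alpha$. As $J$ is monotone, $r\Hb'/\Hb\ge2+\alpha$ on $(0,r_*]$ once $r_*$ is small. This gives \eqref{e:decay}.
\end{proof}

\section{Quantitative spine splitting}\label{s:split}

We isolate the two properties on which the covering argument relies, since we shall need them for the mass ratio as well.

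\begin{definition}\label{d:split}
Let $S$ be a subset of a Euclidean space, with a radius $s_x>0$ given for each $x\in S$. Let $J:S\times(0,20r_0]\to[0,\Lambda]$ be nondecreasing in the second variable, and define the pinching
\[
W(x,r)\coloneqq J(x,20r)-J(x,10r).
\]
For $r\le r_0$, an \emph{$r$-cluster} is a set $S'\subset S$ of diameter at most $r$ on which $s_x\le r$. It has \emph{level $U$} if $J(\cdot,20r)\le U$ on $S'$. We say that $J$ \emph{splits} if:
\begin{enumerate}[(S1)]
\item for each $r$-cluster $S'$ there is an affine $(m-2)$-plane $L$ such that $\dist(y,L)^2\le\Lambda r^2W(y,r)$ for all $y\in S'$;
\item for all $\delta,\eta\in(0,1)$ there is $\delta'\in(0,\eta]$ with the following property. If an $r$-cluster $S'$ of level $U$ contains a point $y$ with $J(y,r/4)\le U-\delta$, then
\begin{equation}\label{e:high}
\{z\in S':J(z,\delta'r)\ge U-\delta'\}
\end{equation}
lies within $\eta r$ of an affine $(m-3)$-plane. For $m=2$ this means that it is empty.
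\end{enumerate}
\end{definition}

If the conclusion of (S2) fails, the set \eqref{e:high} contains points $z_0,\dots,z_{m-2}$, each at distance at least $\eta r$ from the affine span of the preceding ones. We call such points \emph{$\eta r$-independent}.

In the rest of this section $J$ is the function of Proposition \ref{p:mono}, and constants may depend on $\kappa$. For $x\in\Sb$, consider the quadratic form
\[
\mathsf q_{x,r}(e,t)\coloneqq\int_{B_r(x)}|r\partial_ev+tv|^2\Big/\int_{B_r(x)}|v|^2,\qquad(e,t)\in\R^m\times\R.
\]
Including the variable $t$ spares us an estimate on the spatial variations of the frequency.

\begin{lemma}\label{l:nd}
There is $c>0$ such that, for $x\in\Sb$ and $r\le c$, the form $\mathsf q_{x,r}$ has at most $m-2$ eigenvalues below $c$.
\end{lemma}

\begin{proof}
Otherwise there are maps $u_k$ with the same constants, points $x_k$ and radii $r_k\to0$ for which $m-1$ eigenvalues tend to zero. Rescale the average-free parts from $B_{r_k}(x_k)$ to maps $v_k$ on $B_1$ with unit $L^2$ norm. Their energies are bounded by \eqref{e:doub}. Along a subsequence the constant pairs converge to some $A$, and $\|\partial_ev_k+tv_k\|_{L^2}\to0$ for all $(e,t)$ in an $(m-1)$-dimensional subspace. This subspace does not contain $(0,1)$. By Corollary \ref{c:frozen}, $\Oc_A$ and $\Ic_A$ computed for $v_k$ tend to zero on each test function.

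After linear changes of coordinates, $A$ is the pair of identities, the domain is an ellipsoid, and
\[
\|\partial_jv_k-b_jv_k\|_{L^2}\to0\qquad\text{for }j<m,
\]
for some $b=(b_1,\dots,b_{m-1},0)$. We may assume that $|v_k|^2\to f\not\equiv0$ in $L^1$, and that $|Dv_k|^2$ converges weakly to a measure $\mathsf m$. In the sense of distributions, $\Delta f=2\mathsf m$ by the outer variation, and $\partial_jf=2b_jf$ for $j<m$. So $\partial_j\mathsf m=2b_j\mathsf m$ for $j<m$. Next,
\[
\Ic_A(\zeta e_m)=\int\Big(2\sum_{j<m}|\partial_jv_k|^2-|Dv_k|^2\Big)\partial_m\zeta-2\sum_{j<m}\partial_jv_k\cdot\partial_mv_k\,\partial_j\zeta.
\]
In the limit this reads
\[
0=\langle2|b|^2f-\mathsf m,\partial_m\zeta\rangle-\sum_{j<m}b_j\langle\partial_mf,\partial_j\zeta\rangle=-\langle\mathsf m,\partial_m\zeta\rangle.
\]
Hence $\mathsf m=c'e^{2b\cdot\xi}\,d\xi$ for a constant $c'$. By \eqref{e:decay}, $\int_{B_\theta}f\le C\theta^{m+2+\alpha}$. Together with $\Delta f=2\mathsf m$ this gives $\mathsf m(B_\theta)\le C\theta^{m+\alpha}$, so $c'=0$. Then $f\ge0$ is harmonic and vanishes at the origin, so $f\equiv0$. This is a contradiction.
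\end{proof}

\begin{proposition}\label{p:split}
For some $r_0>0$, the function $J$ splits on $\Sb$, with constants independent of the radii $s_x$.
\end{proposition}

\begin{proof}
Write $\partial_{\xi-y}v$ for $Dv(\xi)(\xi-y)$, and let $y\in\Sb$. By \eqref{e:mono}, $W(y,r)\ge cr^{\gamma_0}$, and there is $t\in[10r,20r]$ with $\Vb(y,t)\le CW(y,r)$. Also $|\Ib(y,t)-J(y,10r)|\le CW(y,r)\le C$. With \eqref{e:doub} we get
\begin{equation}\label{e:hom}
\int_{B_{5r}(y)}|\partial_{\xi-y}v-J(y,10r)v|^2\,d\xi\le CW(y,r)\int_{B_r(y)}|v|^2.
\end{equation}
By \eqref{e:doub}, the last integrals at any two points of an $r$-cluster are comparable.

\emph{(S1).} Choose $y_0\in S'$ with $W(y_0,r)\le2\inf_{S'}W(\cdot,r)$. Comparing \eqref{e:hom} at $y$ and at $y_0$ gives
\[
\mathsf q_{y_0,r}\Big(\frac{y-y_0}r,\ J(y,10r)-J(y_0,10r)\Big)\le CW(y,r).
\]
By Lemma \ref{l:nd}, the argument of the form lies within $CW(y,r)^{1/2}$ of the span of the first $m-2$ eigenvectors. Project this span to $\R^m$, translate it by $y_0$, and let $L$ be an $(m-2)$-plane containing the result.

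\emph{(S2).} Suppose that \eqref{e:high} contains $\eta r$-independent points $z_0,\dots,z_{m-2}$. Then $W(z_j,r)\le\delta'$ and $|J(z_j,10r)-U|\le\delta'$. In particular $r^{\gamma_0}\le C\delta'$ and $|U|\le C$. By \eqref{e:hom},
\begin{equation}\label{e:homz}
\int_{B_r(y)}|\partial_{\xi-z}v-Uv|^2\le C(\eta)\,\delta'\int_{B_r(y)}|v|^2
\end{equation}
for $z=z_j$. Taking affine combinations, \eqref{e:homz} also holds for the point $z$ of their affine span nearest to $y$. Put $\tau=|y-z|/r$. By \eqref{e:doub}, it holds for $z=y$ with $C\tau^2+C(\eta)\delta'$ in place of $C(\eta)\delta'$. The definition of $\Eb$, the Cauchy--Schwarz inequality and \eqref{e:mono} then give
\[
\delta\le|J(y,r/4)-U|\le C\tau+C(\eta)\sqrt{\delta'}.
\]
So $\tau\ge c\delta$ if $\delta'$ is small. The $m-1$ vectors $e_j=(y-z_j)/r$ are then linearly independent, and each unit vector in their span has coefficients bounded by $C(\eta,\delta)$.

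Write $r\partial_{e_j}v=(\partial_{\xi-z_j}v-Uv)-\partial_{\xi-y}v+Uv$. Using \eqref{e:homz} and iterating \eqref{e:doub}, we find
\[
\mathsf q_{y,\theta r}(e_j,0)\le C(\eta)\,\theta^2(1+\delta'\theta^{-C})\qquad\text{for }\theta\in(0,1).
\]
Choosing first $\theta$ and then $\delta'$ small, in terms of $\eta$ and $\delta$, we contradict Lemma \ref{l:nd}.
\end{proof}

\section{Coverings, Minkowski bounds and rectifiability}

Let $k=m-2$. Jones' coefficient of a measure $\mu$ is
\[
\beta_\mu(y,s)^2\coloneqq\inf_L\,s^{-k-2}\int_{B_s(y)}\dist(z,L)^2\,d\mu(z),
\]
where $L$ ranges over affine $k$-planes. We use the discrete Reifenberg theorem \cite[Theorem 3.4]{NV1}: there are dimensional constants $\delta_R,C_R>0$ such that, if $B_{t_j}(x_j)\subset B_2$ are disjoint, $\mu=\sum t_j^k\delta_{x_j}$, and
\[
\int_{B_\tau(x)}\int_0^\tau\beta_\mu(y,s)^2\,\frac{ds}s\,d\mu(y)\le\delta_R\tau^k\qquad\text{for all }B_\tau(x)\subset B_2,
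\]
then $\mu(B_1)\le C_R$.

\begin{lemma}\label{l:cover}
Suppose that $J$ splits on $S$. Let $S'$ be a finite $r$-cluster with $|x-y|\ge2s_x$ for all distinct $x,y\in S'$. Then $\sum_{x\in S'}s_x^k\le Cr^k$, where $C$ depends only on the ambient dimension, on $\Lambda$, and on the function $\delta'(\delta,\eta)$.
\end{lemma}

\begin{proof}
Replace $S$ by the given cluster. Let $\mathsf M(U)$ be the supremum of $t^{-k}\sum_{S'}s_x^k$ over all $t\le r_0$ and all $t$-clusters $S'$ of level $U$. Then $\mathsf M(U)\le\#S<\infty$, and $\mathsf M(U)=0$ for $U<0$. We must bound $\mathsf M(\Lambda)$.

Fix a cluster $S'$ of level $U$, rescaled to be a $1$-cluster, and a small $\delta>0$. For $y\in S'$, let $t_y$ be the largest dyadic number in $[s_y,1]$ with $J(y,t_y)\le U-\delta$, and let $t_y=s_y$ if there is none. Then
\begin{equation}\label{e:nodrop}
J(y,20)-J(y,2t_y)\le\delta\qquad\text{if }t_y<1.
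\end{equation}
Selecting in order of decreasing radius, choose $Y\subset S'$ such that the balls $B_{t_y}(y)$, $y\in Y$, are disjoint and $S'$ is the union of the sets
\[
S_y=\{x\in S':|x-y|<2t_y,\ s_x\le t_y\},\qquad y\in Y.
\]

\emph{Step 1: if $\delta$ is small in terms of $\Lambda$, then $\sum_Yt_y^k$ is at most a dimensional constant.} If $k=0$, then (S1) and \eqref{e:nodrop}, applied to a pair of points, show that $\#Y\le1$. Let $k\ge1$, and put $\mu_t=\sum_{y\in Y,\,t_y\le t}t_y^k\delta_y$. We show by induction on dyadic $t\le\frac14$ that $\mu_t(B_t(x))\le C_Rt^k$ for all $x$. This suffices, by disjointness, and it is trivial for very small $t$.

Assume it for dyadic scales below $t$. Covering by smaller balls and using disjointness, we get $\mu_s(B_s(z))\le Cs^k$ for all $z$ and all $s\le4t$. Let $\mu$ be the restriction of $\mu_t$ to $B_t(x)$, and let $y\in\spt\mu$ and $s\le2t$. If $s\le t_y$, then $\beta_\mu(y,s)=0$. Otherwise each $z\in Y\cap B_s(y)$ has $t_z\le s$. So these points form a $2s$-cluster, and (S1) gives
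\[
\beta_\mu(y,s)^2\le4\Lambda s^{-k}\int_{B_s(y)}W(z,2s)\,d\mu_s(z).
\]
For $B_\tau(x')\subset B_{2t}(x)$, Fubini's theorem and \eqref{e:nodrop} now yield
\begin{equation}\label{e:fubini}
\int_{B_\tau(x')}\int_0^\tau\beta_\mu^2\,\frac{ds}s\,d\mu\le C\Lambda\int_{B_{2\tau}(x')}\int_{t_z}^\tau W(z,2s)\,\frac{ds}s\,d\mu_\tau(z)\le C\Lambda\delta\tau^k.
\end{equation}
Fix $\delta$ with $C\Lambda\delta\le\delta_R$. The Reifenberg theorem completes the induction.

\emph{Step 2.} Let $y\in Y$. Either $t_y=s_y$, in which case $S_y=\{y\}$, or $J(y,t_y)\le U-\delta$. In the second case put $t=\min\{4t_y,1\}$, and apply (S2) to the $t$-cluster $S_y$, with $\eta$ to be chosen. We divide $S_y$ into three parts.
\begin{itemize}
\item There are at most $C(\delta')$ points with $s_x>\delta't/20$. They contribute at most $C(\delta')t^k$ to $\sum s_x^k$.
\item The other points with $J(x,\delta't)\ge U-\delta'$ split into $C\eta^{1-k}$ clusters of size $\eta t$ and level $U$. They contribute at most $C\eta\,\mathsf M(U)t^k$.
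\item The remaining points split into $C(\delta')$ clusters of size $\delta't/20$ and level $U-\delta'$. They contribute at most $C(\delta')\mathsf M(U-\delta')t^k$.
\end{itemize}
Summing over $Y$ and using Step 1,
\[
\mathsf M(U)\le C\eta\,\mathsf M(U)+C(\delta')\big(1+\mathsf M(U-\delta')\big),
\]
where the first constant is dimensional. Choose $\eta$ with $C\eta\le\frac12$, absorb the first term, and iterate $\lfloor\Lambda/\delta'\rfloor+1$ times.
\end{proof}

\subsection{Conclusion of Theorem \ref{t:graph}}\label{s:concl1}
It is enough to prove the covering bound for $s\le r\le r_0/2$. Take $s_x\equiv s$, and apply Proposition \ref{p:split} and Lemma \ref{l:cover} to a maximal $2s$-separated subset of $\Sb\cap B_r(x)$. It has at most $C(r/s)^{k}$ points, and the bound follows.

In particular $\mu=\Hc^k|_{\Sb}$ satisfies $\mu(B_r(x))\le Cr^k$. If $k=0$, then $\Sb$ is finite. Otherwise, (S1) and Fubini's theorem give, as in \eqref{e:fubini},
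\[
\int\int_0^{r_0/2}\beta_\mu(y,s)^2\,\frac{ds}s\,d\mu(y)\le C\int\int_0^{r_0/2}W(z,2s)\,\frac{ds}s\,d\mu(z)\le C\mu(\Sb).
\]
By the theorem of Azzam and Tolsa \cite{AT}, a set of finite $\Hc^k$ measure on which the inner integral on the left is a.e.\ finite is $k$-rectifiable. This proves Theorem \ref{t:graph}, and with it Theorem \ref{t:stable}.\qed

\subsection{A Liouville theorem}
Fix $\delta_1$ and $r_1$ in Lemma \ref{l:graph} so that Theorem \ref{t:graph} applies. At $q\in\Ff_Q(T)$ the lemma applies at some scale, and $v\not\equiv0$ on $B_1$ because $q$ is singular. So $\Ff_Q(T)$ is $(m-2)$-rectifiable, which recovers the theorem of \cite{Sk}. The stratum $\mathcal S^{m-2}(T)$ is rectifiable by \cite{NV2}, hence so is $\Nc(T)$. Moreover $\Sb$ has empty interior, so no flat singular point is a limit of regular points of multiplicity $Q$.

\begin{lemma}\label{l:liou}
Let $T$ be area-minimizing mod$(2Q)$ in $\R^{m+1}$, without boundary mod$(2Q)$. Suppose that $\|T\|(\Bb_R)\le Q\theta\omega_mR^m$ for all $R$, where $\theta<\theta_m$. If $T$ has a regular point of multiplicity $Q$, then $T$ is a hyperplane of multiplicity $Q$.
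\end{lemma}

\begin{proof}
Let $\mathcal R$ be a component of the regular set with multiplicity $Q$. By (M3) and the preceding remark, the closed set $\overline{\mathcal R}\setminus\mathcal R$ lies in $\mathcal S^{m-2}(T)$, so it is $\Hc^{m-1}$-null. An $(m-1)$-dimensional flat chain mod$(p)$ supported in such a set vanishes \cite[4.2.26]{Fed}. So $\mathcal R$ is a cycle mod$(2)$.

Any competitor $\mathcal R'$ for $\mathcal R$ mod$(2)$ gives the competitor $T-Q\mathcal R+Q\mathcal R'$ for $T$. Hence $\mathcal R$ is minimizing mod$(2)$, and so it is a minimizing boundary. Its tangent cones at infinity have density at most $\theta$, so they are hyperplanes. By monotonicity, $\overline{\mathcal R}$ is a hyperplane $\pi$.

Let $T^\pm$ be the restrictions of $T$ to the two open half-spaces bounded by $\pi$. Their supports meet $\pi$ only in $\pi\setminus\mathcal R$, so they are cycles mod$(2Q)$. Masses add, so they are minimizing, and hence stationary. A stationary cone in a half-space is supported in the boundary hyperplane. Thus any tangent cone of $T$ at infinity is a minimizer mod$(2Q)$ supported in a hyperplane, and has density at most $Q$. By monotonicity at a point of $\pi$, $T^\pm=0$.
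\end{proof}

\subsection{Conclusion of Theorem \ref{t:modp}}
Let $q_0\in\Nc(T)$ with $\Theta(T,q_0)<Q\theta<Q\theta_m$. Let $S$ be the intersection of $\Nc(T)$ with a small closed ball around $q_0$. By monotonicity, after decreasing this ball and $r_1$, we have $\Bb_{r_1}(q)\Subset\Omega$ and $\|T\|(\Bb_r(q))\le Q\theta\omega_mr^m$ for $q\in S$ and $r\le r_1$. So every limit of rescalings $T_{q_i,t_i}$, with $q_i\in S$ and $t_i\to0$, satisfies the mass bound of Lemma \ref{l:liou}. It suffices to show that $S$ has finite $(m-2)$-content. For $q\in S$, define the flatness scale
\[
\rho_q\coloneqq\max\big(\{0\}\cup\{r\in(0,r_1]:\mathsf f(q,r)\le\delta_1\}\big).
\]

\emph{Step 1: below the flatness scale.} We claim that, for $0<s\le c_1\rho_q$,
\begin{equation}\label{e:below}
\Nc(T)\cap\Bb_{c_1\rho_q}(q)\ \text{ can be covered by $C(\rho_q/s)^k$ balls of radius $s$,}
\end{equation}
with $C$ independent of $q$ and $s$. By Lemma \ref{l:graph} at scale $\rho_q$ and Theorem \ref{t:graph}, we only need a uniform positive lower bound for $\int_{B_1}|v|^2$.

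Suppose that this integral tends to zero along points $q_i$. A limit of $T_{q_i,\rho_{q_i}}$ is then, near the origin, $Q$ copies of one Lipschitz graph of small slope, so it is regular there. If $\rho_{q_i}$ has a positive limit, this contradicts the closedness of $\Nc(T)$. If $\rho_{q_i}\to0$, the limit is a hyperplane of multiplicity $Q$ by Lemma \ref{l:liou}. Then $\mathsf f(q_i,2\rho_{q_i})\to0$, contradicting the definition of $\rho_{q_i}$. This proves \eqref{e:below}.

\emph{Step 2: above the flatness scale.} Given $s>0$, put $s_q=\max\{s,c_1\rho_q/10\}$. Define $\psi_r$ and $\chi_r$ as before, with $d=|\xi-q|$, and let
\[
J(q,r)\coloneqq r^{-m}\int\psi_r\,d\|T\|+C_2r.
\]
The Euclidean mean curvature of $T$ is bounded. So, for large $C_2$, the first variation along $\psi_r(\xi)(\xi-q)$ gives
\begin{equation}\label{e:mass}
r\partial_rJ(q,r)\ge r^{-m-2}\int\chi_r|(\xi-q)^\perp|^2\,d\|T\|(\xi)+r,
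\end{equation}
where $\perp$ is the projection normal to $T$. We claim that $J$ splits on $S$, with $r_0$ and all constants independent of $s$.

Consider a limit $T_\infty$ of $T_{y_i,t_i}$, where $y_i\in S$ and $s_{y_i}\le t_i\to0$. Since $\mathsf f(y_i,20t_i/c_1)>\delta_1$ for large $i$, it is not a hyperplane of multiplicity $Q$. By Lemma \ref{l:liou}, the origin is not a regular point of multiplicity $Q$. Since $y_i\in\Nc(T)$, (M2) shows that it is not a regular point of lower multiplicity, and (M3) shows that it is not classical. Therefore
\begin{equation}\label{e:persist}
0\in\Nc(T_\infty),\qquad\text{while}\qquad\dim_\Hc\Nc(T_\infty)\le m-2.
\end{equation}
In particular, the varifold of $T_\infty$ is not invariant in $\Bb_1$ along $m-1$ independent directions. By compactness there is $c>0$ such that, for $s_y\le r\le c$, the form $e\mapsto r^{-m}\int_{\Bb_r(y)}|e^\perp|^2\,d\|T\|$ has at most $m-2$ eigenvalues below $c$.

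In an $r$-cluster $S'$, choose $y_0$ with $W(y_0,r)\le2\inf_{S'}W(\cdot,r)$. By \eqref{e:mass} at $y$ and at $y_0$, the form centered at $y_0$ is at most $CW(y,r)$ on $(y-y_0)/r$. This gives (S1).

Suppose that (S2) fails for some $\delta,\eta$ and a sequence $\delta'\to0$. The sizes of the clusters tend to zero, by \eqref{e:mass}. Blow up at the points $y$ of (S2). We obtain $T_\infty$ as in \eqref{e:persist}, a number $U$, and $\eta$-independent points $z_0,\dots,z_{m-2}\in\overline\Bb_1$. The weighted mass ratio $J_\infty(z,t)=t^{-m}\int\psi_t\,d\|T_\infty\|$ satisfies
\[
J_\infty(z_j,t)=U\quad\text{for }0<t\le20,\qquad J_\infty(0,\tfrac14)\le U-\delta.
\]
By the monotonicity formula, the varifold of $T_\infty$ agrees in $\Bb_{19}$ with a cone which is invariant along the affine span $L$ of the $z_j$ and has its vertices on $L$. If $0\in L$, then $J_\infty(0,\frac14)=U$, which is false. If $0\notin L$, then these symmetries and $0\in\Nc(T_\infty)$ produce an $(m-1)$-dimensional subset of $\Nc(T_\infty)$, contradicting \eqref{e:persist}. So (S2) holds.

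\emph{Step 3: summation.} Let $s\le r_0$. By Vitali's lemma there is a finite set $Y\subset S$ such that the balls $\Bb_{2s_q}(q)$, $q\in Y$, are disjoint and the balls $\Bb_{10s_q}(q)$ cover $S$. Boundedly many points of $Y$ have $s_q>r_0$, and the others split into boundedly many $r_0$-clusters. By Step 2 and Lemma \ref{l:cover}, $\sum_Ys_q^k\le C$.

Each set $S\cap\Bb_{10s_q}(q)$ can be covered by $C(s_q/s)^k$ balls of radius $s$. This is trivial if $s_q=s$, and is \eqref{e:below} otherwise. Hence $S$ can be covered by $Cs^{2-m}$ balls of radius $s$, with $C$ independent of $s$.\qed

\end{document}
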